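\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{exa}{Example}
\newtheorem*{conv}{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\id}{id}

\title[Resolution towers and real algebraic sets]{Resolution towers and the topological characterization of real algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
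Akbulut and King proposed to characterize real algebraic sets, up to homeomorphism, as the spaces obtained by gluing closed smooth manifolds along monomial maps. For this the gluing maps have to be submersive, which was known to be achievable only up to dimension three. We complete the characterization in all dimensions: a compact space is homeomorphic to a real algebraic set if and only if it admits a submersive resolution tower. This extends to arbitrary singularities the criterion that a p-stratifold with isolated singularities is algebraic exactly when it has a resolution.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A resolution of singularities presents a singular space as the image of a closed manifold. It says little about the singular set, so one resolves that as well, and so on. The outcome is a recipe for building the space one dimension at a time, in which each closed manifold is attached to the previous stage along a union of hypersurfaces. Akbulut and King \cite{AK4} call such a recipe a resolution tower. They proposed that the existence of a suitable tower of \emph{smooth} manifolds is what distinguishes real algebraic sets among topological spaces. We prove that this is so.

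For isolated singularities there is a single attaching map, and it is locally constant. This case is settled by \cite{AK1}. In the formulation of Grinberg \cite[Cor.~3]{G}, the compact p-stratifolds that come from algebraic sets with isolated singularities are those having a resolution. In general the attaching maps matter, and we begin by describing them. Manifolds have pure dimension and may be empty or disconnected.

\begin{defn}
A \emph{tico} in a closed manifold $M$ is a finite family $\cA$ of closed connected hypersurfaces in general position. Its members are called \emph{sheets}, and their union is written $|\cA|$. Each sheet $A$ carries an induced tico, formed by the components of the sets $A\cap A'$ with $A'\ne A$. The vector fields tangent to all sheets are the sections of a vector bundle $T^{\log}M$. In coordinates in which the sheets are $x_1=0,\dots,x_s=0$, it has the frame $x_1\partial_1,\dots,x_s\partial_s,\partial_{s+1},\dots,\partial_m$.

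A smooth map $p\colon(M,\cA)\to(N,\cB)$ is \emph{monomial} if there are integers $e_{AB}\ge0$, its \emph{exponents}, such that local equations $x_A$, $y_B$ of the sheets satisfy
\[
y_B\circ p=u_B\prod_{A\in\cA}x_A^{e_{AB}}
\]
with $u_B$ smooth and nowhere zero. The differential of $p$ then extends from $M-|\cA|$ to a bundle map $T^{\log}M\to T^{\log}N$. We call $p$ a \emph{log submersion} if this map is onto on every fibre.
\end{defn}

\begin{defn}
A \emph{submersive tower} for a compact Hausdorff space $X$ consists of closed subsets $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_n=X$, closed smooth $i$-manifolds $V_i$ with ticos $\cA_i$, and continuous maps $\pi_i\colon V_i\to X_i$, subject to the following conditions.
\begin{itemize}
\item[(T1)] $\pi_i^{-1}(X_{i-1})=|\cA_i|$, and $\pi_i$ maps $V_i-|\cA_i|$ bijectively onto $X_i-X_{i-1}$.
\item[(T2)] For $j<i$ the set $\pi_i^{-1}(X_j)$ is a union of sheets. The least $j$ with $\pi_i(A)\subset X_j$ is called the \emph{level} of the sheet $A$.
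\item[(T3)] For each sheet $A\in\cA_i$ of level $j$ there is a log submersion $p_A\colon A\to V_j$ with $\pi_i|_A=\pi_j\circ p_A$.
\end{itemize}
\end{defn}

Thus $X$ is obtained from the disjoint union of the $V_i$ by identifying $a\in A$ with $p_A(a)$. The definition belongs entirely to differential topology.

\begin{exa}[Isolated singularities]
Let $X$ be a compact $n$-dimensional p-stratifold with isolated singularities whose links bound. By \cite{AK1} the links bound regular neighbourhoods of ticos. Gluing these in gives a closed manifold $V_n$, and collapsing the ticos gives back $X$. Taking for $V_0$ the singular set, we get a submersive tower with only two nonempty stages.
\end{exa}

\begin{exa}[Folds]
Attach $S^2$ to a circle by a map of the equator that folds it onto an arc. Let $X_0$ consist of the ends of the arc, and let $V_2$ be $S^2$ blown up at the two fold points. Near the new sheets the attaching map reads $y=\pm x^2$. Since $dy/y=2\,dx/x$, it is a log submersion. Some condition of this kind is needed. If the regular values of the attaching map have unboundedly many preimages, the resulting space is not even a polyhedron.
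\end{exa}

Our main result is the following.

\begin{thm}\label{main}
A compact Hausdorff space is homeomorphic to a real algebraic set if and only if it admits a submersive tower. A locally compact Hausdorff space is homeomorphic to a real algebraic set if and only if its one-point compactification admits a submersive tower.
\end{thm}

Sullivan \cite{Su} showed that links in real algebraic sets have even Euler characteristic. This condition is sufficient up to dimension two, and Akbulut and King found a complete set of five local conditions in dimension three \cite{AK4}. In higher dimensions there are results for special classes, such as closed PL manifolds \cite{AK2,AT}. There are also further necessary conditions, of which McCrory and Parusi\'nski \cite{MP1} found at least $2^{43}-43$ in dimension four.

Resolution towers were introduced in order to obtain a criterion valid in every dimension. Hironaka's theorem provides each compact real algebraic set with a tower, and \cite{AK4} shows that towers with certain further properties can be made algebraic. The two halves did not meet. The second needs submersive attaching maps, and the first was known to produce them only up to dimension three. Accounts of this gap are given in \cite[\S3]{A}, \cite{MP2} and \cite[\S1]{GT}, and it was expected to require a resolution theorem for maps. The toroidalization theorems of \cite{ADK,ATW} treat one morphism and modify both its source and its target. In a tower, however, the same manifold contains the sources of some maps and is the target of others.

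We close the gap in \S\ref{exist} by a different route. We embed $\R^n$ by a family of polynomials closed under differentiation, as in Thom's lemma, and take the closures of all its strata in toric varieties. A triangular structure on the tangent spaces then makes all attaching maps log submersions at once. In \S\ref{alg} we turn to the converse. It is a version of the algebraization theorem of \cite{AK4}. As our definition asks for little, and in particular for nothing about the homology of the strata, we give an independent proof. It occupies \S\ref{proofs}.

Theorem~\ref{main} has consequences whose statements do not mention towers.

\begin{cor}\label{cor}
The following spaces are homeomorphic to real algebraic sets:
\begin{itemize}
\item[(a)] every compact arc-symmetric semialgebraic set, in particular every compact Nash set and every connected component of a compact real algebraic set;
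\item[(b)] every finite covering space of a compact real algebraic set.
\end{itemize}
\end{cor}

Part (a) solves the compact algebraization problem of Ghiloni and Tancredi \cite{GT} up to homeomorphism. They ask for a semialgebraic homeomorphism, which we do not claim. Nor do we reduce the criterion of Theorem~\ref{main} to a list of numerical invariants, as was done in dimension three.

\section{Existence of submersive towers}\label{exist}

A closed semialgebraic set $X\subset\R^n$ is \emph{arc-symmetric} \cite{Ku} if it contains every real analytic arc $\gamma\colon(-1,1)\to\R^n$ with $\gamma((-1,0))\subset X$. Real algebraic sets and compact Nash sets have this property, and so do their connected components.

\begin{thm}\label{existence}
Every compact arc-symmetric semialgebraic set admits a submersive tower.
\end{thm}

The proof takes place in $\C^n$ and uses a variant of the stratifying families of \cite[\S9.1]{BCR}.

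\begin{defn}
A \emph{Thom family} is a finite set $F=F_1\sqcup\dots\sqcup F_n$, where $F_k\subset\R[x_1,\dots,x_k]$ is a nonempty set of polynomials that are monic of positive degree in $x_k$, such that:
\begin{itemize}
\item if $f\in F_k$ has degree $d>1$ in $x_k$, then $d^{-1}\partial f/\partial x_k\in F_k$;
\item the number of distinct complex roots $x_k$ of $P_k=\prod_{f\in F_k}f$ depends only on which members of $F_1\cup\dots\cup F_{k-1}$ vanish at $(x_1,\dots,x_{k-1})\in\C^{k-1}$.
\end{itemize}
\end{defn}

Any finite set of nonconstant real polynomials is contained in a Thom family, up to constant factors and a linear change of coordinates. Indeed, make them monic in $x_n$ and adjoin $x_n$ and the derivatives. The sets where $P_n$ has at most a given number of distinct roots are algebraic subsets of $\C^{n-1}$ defined over $\R$. Repeat the procedure with their equations, changing only $x_1,\dots,x_{n-1}$.

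Fix a Thom family. Each $F_k$ has a member of degree one in $x_k$, so $F$ embeds $\C^n$ in $\C^F$ as a closed subvariety. For $\alpha\subset F$ let $T_\alpha=(\C^*)^\alpha\subset\C^F$ be the torus on which exactly the coordinates in $\alpha$ are nonzero. Put
\[
U_\alpha=\C^n\cap T_\alpha,\qquad d(\alpha)=\#\{k: F_k\subset\alpha\},
\]
where $U_\alpha$ has the reduced structure. A prime denotes the corresponding object for the family $F'=F-F_n$ on $\C^{n-1}$. Over $U_{\alpha'}$ the distinct roots of $P_n$ form an unramified covering, along which each $f\in F_n$ has locally constant multiplicity. If $F_n\subset\alpha$, then $U_\alpha$ is the complement of this covering in $U_{\alpha'}\times\C$. Otherwise it is a union of components of the covering. By induction $U_\alpha$ is smooth of pure dimension $d(\alpha)$, or empty.

For $w\in\Z_{\ge0}^\alpha$ let $\cU_w\subset T_\alpha\times\C$ be the closure of
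\[
\{(\tau^{-w}u,\tau): u\in U_\alpha,\ \tau\ne0\}.
\]
It is flat over $\C$, and its scheme-theoretic fibre over $\tau=0$ is the \emph{initial degeneration} $\ini_wU_\alpha$. The base change $\tau\mapsto\tau^m$ turns $\cU_w$ into $\cU_{mw}$. So $\ini_wU_\alpha$ does not change when $w$ is replaced by a positive multiple.

We need a valuative form of Thom's lemma.

\begin{lem}\label{thom}
Let $G$ be a set of monic polynomials of positive degree over $\C((\tau))$ that contains, up to constant factors, the nonconstant derivatives of its members. Let $t_1\neq t_2$ be Laurent series. Suppose that some $f\in G$ has a root $\theta\in\C((\tau))$ with $\ord(t_2-\theta)\ge\ord(t_1-t_2)$. Then there is $g\in G$ such that $g(t_1)$ and $g(t_2)$ are not both zero, and their ratio is not congruent to $1$ modulo $\tau$.
\end{lem}

\begin{proof}
Substitute $t=t_2+(t_1-t_2)s$ in $f$, and divide by a power of $\tau$ to get a polynomial over $\C[[\tau]]$ with nonzero reduction. The reduction has a root, so its degree $e$ is positive. The $(e-1)$st derivative is proportional to some $g\in G$. Its reduction has degree one, and hence takes different values at $s=0$ and $s=1$.
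\end{proof}

\begin{prop}\label{schoen}
Every $\ini_wU_\alpha$ is smooth of pure dimension $d(\alpha)$, or empty, and the projection $\ini_wU_\alpha\to\ini_{w'}U_{\alpha'}$ is a submersion.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Fix $z\in\ini_wU_\alpha$, with image $z'$. By induction $\cU_{w'}$ is a complex manifold on which $\tau$ is a submersion. Let $B\subset\cU_{w'}$ be a small polydisc centred at $z'$ with $\tau$ as a coordinate, and put $B^*=B-\{\tau=0\}$. It suffices to show that near $z$ the variety $\cU_w$ is a manifold that submerses to $B$. We may replace $w$ by a multiple at any time.

Since $w'\ge0$, the map $(u,\tau)\mapsto\tau^{w'}u$ sends $B$ holomorphically to $\C^{n-1}$, and it sends $B^*$ into $U_{\alpha'}$. We regard the members of $F_n$ as polynomials in $t=x_n$ over $B$. As $\pi_1(B^*)=\Z$, after passing to a multiple of $w$ the distinct roots $\theta_a$ of $P_n$ are single-valued on $B^*$. They are bounded, and so holomorphic on $B$. They do not meet on $B^*$. Hence each difference $\theta_a-\theta_b$ with $a\neq b$ is a power of $\tau$ times a unit.

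\smallskip
\emph{Case 1: $F_n\not\subset\alpha$.} Over $B^*$, the set $\cU_w$ is the union of the graphs of the maps $(\tau^{-w_f}f(\theta_a))_{f\in\alpha\cap F_n}$, taken over those $\theta_a$ at which exactly the members of $F_n-\alpha$ vanish. Each entry is a power of $\tau$ times a unit. So the closure of such a graph can contain $z$ only if all entries are units, and then it is a graph over $B$. Two of these graphs cannot both contain $z$. To see this, restrict to the $\tau$-axis of $B$ and apply Lemma~\ref{thom} with $t_1=\theta_a$ and $t_2=\theta=\theta_b$. Thus $\cU_w\to B$ is a local isomorphism at $z$.

\smallskip
\emph{Case 2: $F_n\subset\alpha$.} Choose a holomorphic arc in $\cU_w$ through $z$ on which $\tau\not\equiv0$. After passing to a multiple of $w$, it is parametrized by $\tau$, and it comes from an arc $(b(\tau),t(\tau))$ in $B\times\C$. Let $\theta$ be a root for which $r=\ord(t(\tau)-\theta(b(\tau)))$ is largest. Substitute $t=\theta+\tau^rs$, so that $s$ has a limit $s_0$ along the arc. Each factor
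\[
t-\theta_a=\tau^rs+(\theta-\theta_a)
\]
is a power of $\tau$ times a holomorphic function of $(b,s)$, which by the choice of $\theta$ is nonzero at $(z',s_0)$. Comparing orders along the arc, we get for each $f\in F_n$
\[
f=\tau^{w_f}\phi_f(b,s),\qquad \phi_f(z',s_0)=z_f\ne0,
\]
where $\phi_f$ is holomorphic in $b$ and polynomial in $s$.

If $\theta$ is a root of $f$, then $\phi_f(z',\cdot)$ has degree $e\ge1$. Let $g\in F_n$ be proportional to $\partial_t^{e-1}f$. Then $\phi_g$ is proportional to $\partial_s^{e-1}\phi_f$, so $\phi_g(z',\cdot)$ has degree one. Therefore $(b,s)\mapsto(b,(\phi_f)_{f\in F_n})$ embeds a neighbourhood of $(z',s_0)$ as a smooth branch $\mathcal V$ of $\cU_w$ at $z$, and $\mathcal V$ submerses to $B$.

It remains to exclude other branches. Another branch would contain an arc that tends to $z$ and otherwise avoids $\mathcal V$ and $\{\tau=0\}$. Again we may assume that it has the form $(b_1(\tau),t_1(\tau))$. Put $t_2=\theta(b_1)+\tau^rs_0$. For every $f\in F_n$, both $\tau^{-w_f}f(b_1,t_1)$ and $\tau^{-w_f}f(b_1,t_2)$ tend to $z_f$. Lemma~\ref{thom} gives $\ord(t_1-t_2)>\ord(t_2-\theta(b_1))=r$. So $s$ tends to $s_0$ along this arc, and the arc lies in $\mathcal V$. This is a contradiction.
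\end{proof}

Subvarieties of tori with smooth initial degenerations are the sch\"on varieties of Tevelev \cite{Te}, and we use his construction of their compactifications. Luxton and Qu \cite{LQ} obtained sch\"on open subsets of arbitrary varieties from Hironaka's theorem. The additional information in Proposition~\ref{schoen} is the chain of submersions.

\begin{proof}[Proof of Theorem~\ref{existence}]
Choose a Thom family $F$ such that $X$ is described by sign conditions on its members.

\smallskip
\emph{The manifolds.} A smooth fan $\Sigma_\alpha$ subdividing the orthant $\R_{\ge0}^\alpha$ defines a smooth toric variety $Y_\alpha$ with a proper map $\pi\colon Y_\alpha\to\C^\alpha\subset\C^F$. Let $\overline U_\alpha$ be the closure of $U_\alpha$ in $Y_\alpha$, and put
\[
\mathcal Z=\{(y,z)\in Y_\alpha\times T_\alpha: zy\in\overline U_\alpha\}.
\]
If $\Sigma_\alpha$ refines the Gr\"obner fan of $U_\alpha$, then $\mathcal Z$ is flat over $Y_\alpha$; compare \cite[Thm.~1.7, Prop.~2.5]{Te}. Indeed, the projective closures of the translates $y^{-1}U_\alpha$ define an equivariant map from $T_\alpha$ to a Hilbert scheme. It extends to $Y_\alpha$ for such a fan. The induced family is flat, hence equal to the closure of its part over $T_\alpha$, and $\mathcal Z$ is an open subset of it.

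We choose the smooth fans $\Sigma_\alpha$ by induction on $\#\alpha$, so that $\Sigma_\alpha$ refines
\begin{itemize}
\item the Gr\"obner fan of $U_\alpha$,
\item the subdivision by the hyperplanes $w_f=w_g$,
\item the preimages of the fans $\Sigma_\beta$, for $\beta\subsetneq\alpha$, under the coordinate projections.
\end{itemize}
Every point of $Y_\alpha$ is a translate of some $y_w=\lim_{\tau\to0}\tau^w$ with $w\ge0$. By flatness the fibre of $\mathcal Z$ over $y_w$ is $\ini_wU_\alpha$. So $\mathcal Z\to Y_\alpha$ is smooth, by Proposition~\ref{schoen}. Under the isomorphism $\mathcal Z\cong\overline U_\alpha\times T_\alpha$ this map becomes $(u,z)\mapsto z^{-1}u$. Hence $\overline U_\alpha$ is smooth and transverse to all torus orbits.

The torus action trivializes the log tangent bundle of $Y_\alpha$. So the log tangent space of $\overline U_\alpha$ at $y$ is a subspace $L_y\subset\C^\alpha$ of dimension $d(\alpha)$. If $y=zy_w$, then $L_y$ is the tangent space of $\ini_wU_\alpha$ at $z$, in the invariant trivialization. Indeed, both are the limit of the tangent spaces of $U_\alpha$ at $\tau^wz(\tau)$, where $z(\tau)$ is a section of $\cU_w$ through $z$. Applying Proposition~\ref{schoen} to all the families $F_1\cup\dots\cup F_k$, we obtain the following triangular form.
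\begin{itemize}
\item[$(*)$] For each $k$ with $F_k\subset\alpha$ there is $\xi_k\in L_y$ whose coordinates in $F_1\cup\dots\cup F_{k-1}$ vanish and whose coordinates in $F_k$ do not all vanish.
\end{itemize}

\emph{The maps.} Let $\rho$ be a ray of $\Sigma_\alpha$, let $\alpha-\beta$ be its support, and let $D_\rho\subset Y_\alpha$ be its divisor. The projection $\R^\alpha\to\R^\beta$ kills $\rho$, and it induces a dominant toric morphism $D_\rho\to Y_\beta$ that commutes with $\pi$. The dense part of $\overline U_\alpha\cap D_\rho$ lying in the open orbit of $D_\rho$ is mapped into $\C^n\cap T_\beta=U_\beta$. By restriction we get a monomial map
\[
p_\rho\colon\overline U_\alpha\cap D_\rho\longrightarrow\overline U_\beta .
\]
Its logarithmic differential $L_y/\C\rho\to L_{p_\rho(y)}$ is induced by the projection $\C^\alpha\to\C^\beta$. By $(*)$, the vectors $\xi_k$ with $F_k\subset\beta$ have linearly independent projections. There are $d(\beta)$ of them, so the differential is onto. In particular $d(\beta)<d(\alpha)$ whenever the source of $p_\rho$ is nonempty.

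\smallskip
\emph{Real points.} Everything so far is defined over $\R$. Let $W_\alpha$ be the union of those connected components of the manifold $\overline U_\alpha(\R)$ that $\pi$ maps into $X$. It is compact because $\pi$ is proper. The toric divisors cut out a tico on it.

We claim that $X\cap U_\alpha\subset W_\alpha$. The signs of the members of $F$ are locally constant on $U_\alpha(\R)$, so $X\cap U_\alpha$ lies in the interior of $\pi^{-1}(X)$ in $\overline U_\alpha(\R)$. This interior is closed, as one sees by applying arc-symmetry to straight segments in a convex analytic chart. The claim follows. It implies that $p_\rho$ maps $W_\alpha\cap D_\rho$ into $W_\beta$. This map is a log submersion, because its complexification is one.

Now put
\[
V_i=\bigsqcup_{d(\alpha)=i}W_\alpha,\qquad X_i=X\cap\bigcup_{d(\alpha)\le i}U_\alpha,\qquad \pi_i=\pi|_{V_i}.
\]
The set $X_i$ is closed, being the part of $X$ where at least $n-i$ of the $P_k$ vanish. A sheet in $D_\rho$ has level $d(\beta)$, and (T1) and (T3) have been verified. For (T2), let $y\in W_\alpha$ lie in the orbit of a nonzero cone $\sigma$. The supports of the rays of $\sigma$ are nested, since $\Sigma_\alpha$ refines the hyperplanes $w_f=w_g$. If $\rho$ has the largest support $\alpha-\beta$, then $\pi(y)\in U_\beta$. So if $\pi(y)\in X_j$, then $y$ lies on a sheet of level at most $j$.
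\end{proof}

\section{Algebraization of towers}\label{alg}

The other half of Theorem~\ref{main} holds in the following more precise form.

\begin{thm}\label{algebraization}
Let $X$ be a compact Hausdorff space with a submersive tower. Then there is a homeomorphism of $X$ onto a real algebraic set that takes each $X_i$ to an algebraic subset.
\end{thm}

One would like to make the $V_i$ nonsingular algebraic sets and the $p_A$ regular maps. Such an approach requires certain homology classes of the $V_i$ to be algebraic. But some closed manifolds have classes that are not algebraic on any nonsingular model \cite{BD}. We avoid this obstacle by using sets that are $C^k$ manifolds but may be singular in the algebraic sense.

A subset of $\R^N$ is \emph{constructible} if it is a Boolean combination of real algebraic sets. The image of a constructible set under an injective polynomial map is constructible; see \cite{Pa}. (This follows by induction on the dimension, since the number of real points in a finite fibre is generically constant modulo $2$.)

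Let $\cC^k$ denote the $C^k$ functions on Euclidean spaces whose partial derivatives of orders $0,\dots,k$ all have constructible graphs. By the fact just quoted, this class is closed under composition, ring operations, and division by nowhere vanishing functions. Its members are semialgebraic, and differentiation maps $\cC^k$ to $\cC^{k-1}$. Functions of this kind are also studied in \cite{CMS}. We prove what we need about them.

\begin{defn}
A \emph{model} of class $k$ is a compact $C^k$ submanifold $M\subset\R^N$ for which there is a map $h\colon\R^N\to\R^r$ with components in $\cC^k$ such that $M=h^{-1}(0)$ and $TM=\ker dh$ along $M$. We call $h$ \emph{equations} of $M$. A map on a subset of $\R^N$ is \emph{admissible} if it is the restriction of a map with components in $\cC^k$.

Homology has coefficients in $\Z_2$. A homology class of $M$ is \emph{algebraic} if it has the form $g_*[N]$, where $N$ is a compact nonsingular real algebraic set and $g\colon N\to M$ is regular. The model $M$ is \emph{good} if all its homology classes are algebraic. A family of hypersurfaces in general position in a good model, for instance a tico, is \emph{good} if all intersections of its members are good models.
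\end{defn}

Compact nonsingular algebraic sets are models of every class. Spheres and Grassmannians are good \cite[\S11.3]{BCR}, and so are products of good models.

\begin{conv}
The remaining assertions about models and approximation are made with \emph{finite loss of differentiability}. This means that for each $k$ there is an $l$ such that, if the data have class $l$, then the objects produced have class $k$ and the approximations hold in the $C^k$ topology. The number $l$ depends only on $k$, the dimensions of the manifolds, the numbers of sheets and the exponents. It never depends on the embeddings or on the equations. We therefore usually suppress the class, and ``smooth'' means of sufficiently high class. The next theorem supplies models of every finite class, so these losses do no harm.
\end{conv}

\begin{thm}\label{good}
Let $M$ be a closed $C^\infty$ manifold with a tico $\cA$, and let $k\geq2$. There is a $C^k$ diffeomorphism of $M$ onto a good model of class $k$ that takes $\cA$ to a good tico.
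\end{thm}

The closest earlier result is that every closed smooth manifold is homeomorphic to an algebraic set with algebraic homology \cite{AK3}. We need differentiability, because it allows us to approximate maps. Call a sheet $A$ \emph{horizontal} for a monomial map if $e_{AB}=0$ for all $B$.

\begin{thm}\label{monomial}
Let $p\colon(M,\cA)\to(N,\cB)$ be a monomial map between good models with good ticos. Let $Z$ be a union of horizontal sheets, on each of which $p$ is admissible. Then $p$ can be approximated by admissible monomial maps that have the same exponents and agree with $p$ on $Z$.
\end{thm}

Submersivity is used only in the following stability property.

\begin{lem}\label{stable}
Let $p\colon(M,\cA)\to(N,\cB)$ be a log submersion of closed manifolds, and let $Z$ be a union of horizontal sheets. Let $p'$ be a monomial map with the same exponents that is sufficiently close to $p$ and agrees with $p$ on $Z$. Then $p=p'\circ\phi_1$, where $\phi_t$ is the flow of a time-dependent vector field that is tangent to all sheets and vanishes on $Z$.
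\end{lem}

These results embed $X$ as a constructible set. The last step is a variant of the blowing-down construction of \cite{AK1}.

\begin{lem}\label{constructible}
On every compact constructible set $X\subset\R^N$ there is a continuous map $X\to\R^m$ whose graph is a real algebraic set.
\end{lem}

\section{Proofs}\label{proofs}

\subsection{Admissible functions}

We start with some elementary remarks.

\smallskip
(E1) Let $C$ be closed and constructible. Let $f$ be a $C^k$ function off $C$ whose derivatives of orders $0,\dots,k$ have constructible graphs and tend to zero at $C$. Then the extension of $f$ by zero lies in $\cC^k$.

(E2) Let $g$ be admissible on a model $M$ with equations $h$. Let $P$, $Q$ be polynomials with $Q(g)$ nowhere zero on $M$. Then $P(g)/Q(g)$ is admissible on $M$, being the restriction of $P(g)Q(g)/(Q(g)^2+|h|^2)$. The Moore--Penrose inverse $J^+$ is a regular function on the matrices $J$ of a given rank. So $(dh)^+$ and the orthogonal projection $\Pi=1-(dh)^+dh$ onto $TM$ are admissible on $M$.

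(E3) Products of models, disjoint unions of models of equal dimension, graphs of admissible maps, and transverse preimages of models under admissible maps are models.

(E4) Following \cite{AK4}, call a compact set $Z\subset\R^N$ \emph{nice} if it is the zero set of finitely many admissible functions $h_i$ such that every smooth function vanishing on $Z$ has the form $\sum a_ih_i$ with smooth $a_i$. Approximating the $a_i$ by polynomials gives a relative Weierstrass theorem:
\begin{quote}
A smooth function that is admissible on a nice set $Z$ can be approximated, on compact sets, by admissible functions that agree with it on $Z$.
\end{quote}
Models are nice, and so are graphs of admissible maps on nice sets. The union of two disjoint nice sets, with generators $h$ and $h'$, is nice. A function admissible on both parts is admissible on the union, as one sees by using $|h|^2/(|h|^2+|h'|^2)$.

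(E5) If $g\colon N\to M$ is an admissible map of models, then $g_*[N]$ is algebraic. Indeed, the graph $\Gamma$ of $g$ is constructible, so it agrees with its Zariski closure outside a set of smaller dimension. A resolution \cite{Hi} of that closure is therefore a compact nonsingular algebraic set that maps regularly into $\Gamma$, with degree one over each component. Consequently admissible maps send algebraic classes to algebraic classes.

\begin{lem}\label{inverse}
Let $g\colon M\to\R^N$ be an admissible embedding of a model. Then $g(M)$ is a model and $g^{-1}$ is admissible. No differentiability is lost, provided the class $k$ is at least $2$.
\end{lem}

\begin{proof}
The graph of $g$ is a model that projects to $\R^N$ by an embedding. We remove the other coordinates one at a time. So let $\Gamma\subset\R^N\times\R$ be a model, with equations $h(x,y)$, that projects to $\R^N$ by an embedding. It suffices to find $\phi'\in\cC^k$ whose graph contains $\Gamma$, for then $h(x,\phi'(x))$ are equations of the projection.

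Compactify $\R^{N+1}$ to $\mathbb T=(\RP^1)^{N+1}$ and put $\rho=(1+y^2)\prod(1+x_i^2)$. Near infinity $1/|h|$ and the derivatives of $h$ grow at most polynomially, since they are semialgebraic. So for large $K$ the functions
\[
\rho^{-K}h_i\qquad\text{and}\qquad \rho^K|h|^2/(1+\rho^K|h|^2)
\]
extend to $C^2$ functions on $\mathbb T$, the last one with value $1$ at infinity. We use them as the equations $h_i$ of $\Gamma$ in $\mathbb T$.

Choose a $C^k$ function $\phi$ with compact support whose graph contains $\Gamma$. The function $\sigma=(y-\phi(x))/(1+y^2)$ on $\mathbb T$ vanishes transversally on the disjoint union of the graph of $\phi$ and $\{y=\infty\}$. So it is a combination, with $C^1$ coefficients, of the functions $h_i/(1+y^2)$ and $h_iy/(1+y^2)$. Approximate the coefficients in the $C^1$ topology by regular functions. The result $\sigma'$ vanishes transversally on the disjoint union of $\{y=\infty\}$ and the graph of a function $\phi'$, and this graph contains $\Gamma$. On $\R^{N+1}$ we have $\sigma'\in\cC^k$. So $\phi'$ has a constructible graph, and implicit differentiation shows that $\phi'\in\cC^k$.
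\end{proof}

\begin{lem}\label{hadamard}
Let $M\subset\R^N$ be a model with equations $h$, and let $f$ be an admissible function on $\R^N$ that vanishes on $M$. Then $f=a\,h$ for an admissible row vector $a$ with $a=df\,(dh)^+$ on $M$.
\end{lem}

\begin{proof}
Let $\Xi$ be an admissible extension of $(dh)^+$ from $M$ to $\R^N$. For $m\in M$ and a normal vector $v$ at $m$, the vector field $\Xi h$ has the value $v+O(|v|^2)$ at $m+v$. Put $f_1=f$ and
\[
f_{s+1}=f_s-s^{-1}\,df_s\,\Xi h .
\]
By Euler's identity and induction, $f_s$ vanishes to order $s$ along $M$. For $K=k+2$ the row vector $f_Kh^T/|h|^2$ extends by zero to class $\cC^k$, by (E1). Take
\[
a=\sum_{s<K}s^{-1}\,df_s\,\Xi+f_Kh^T/|h|^2 .
\]
On $M$ all terms but the first vanish.
\end{proof}

\subsection{Approximation}

The next lemma is the central step of Tognoli's argument \cite{To}, adapted to models.

\begin{lem}\label{cut}
Let $\Phi\colon W\to Q$ be a smooth map of models. Let $t\colon W\to\R$ be smooth, with regular value $0$, and let $t^{-1}(0)$ be the disjoint union of closed manifolds $M$ and $N$. Suppose that $N$ is a model, that $Z\subset M$ is nice, and that $\Phi$ is admissible on $N$ and on $Z$. Then the graph of $\Phi|_M$ can be approximated by models $M'\subset W\times Q$ that contain the graph of $\Phi|_Z$.
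\end{lem}

\begin{proof}
Let $Q\subset\R^m$, with tangent projection $\Pi$ and nearest point retraction $r$. By (E4) there is an admissible $G\colon W\to\R^m$ close to $\Phi$ and equal to $\Phi$ on $N\cup Z$. Consider the compact set
\[
\hat W=\{(w,q)\in W\times Q:\ \Pi(q)(G(w)-q)=0\}.
\]
The graph $W'$ of $r\circ G$ is open and closed in $\hat W$. Along $W'$ the displayed equations cut out the tangent space of $W'$.

Choose a smooth function $\tau$ on the ambient space that equals $t(w)$ near $W'$ and equals $1$ near $\hat W-W'$. It vanishes on the graphs $N'$ and $Z'$ of $\Phi|_N$ and $\Phi|_Z$. Approximate it by an admissible $\tau'$ that also vanishes there. The zero set of $\tau'$ in $\hat W$ is a hypersurface of $W'$, and it is a model. Its part near $N'$ contains $N'$ and so equals $N'$. The remaining part $M'$ is close to the graph of $\Phi|_M$ and contains $Z'$.

It remains to separate $M'$ from $N'$. Let $h$ be equations of $M'\sqcup N'$ and let $h'$ be equations of $N'$. Near $N'$ both $|h|$ and $|h'|$ are comparable to the distance from $N'$. So for large $K$ the function $\chi=|h'|^{2K}/(|h|^2+|h'|^{2K})$, extended by zero on $N'$, is admissible by (E1). Then $(h,\chi-1)$ are equations of $M'$.
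\end{proof}

We use the following relative form of the Nash--Tognoli theorem \cite{BT}, \cite[\S2.8]{AK4}. Let a compact nonsingular real algebraic set $N$ be a smooth submanifold, with trivial normal bundle, of a closed manifold $W$. Then $W$ is diffeomorphic to a nonsingular real algebraic set, by a map that takes $N$ biregularly onto an algebraic subset.

\begin{prop}\label{approx}
Let $Q$ be a good model.
\begin{itemize}
\item[(a)] Every embedding $f\colon M\to Q$ of a closed manifold can be approximated by embeddings whose images are models.
\item[(b)] Let $M$ be a good model, let $Z\subset M$ be nice, and let $f\colon M\to Q$ be smooth and admissible on $Z$. Then $f$ can be approximated by admissible maps that agree with $f$ on $Z$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The unoriented bordism of $Q$ is generated, over the bordism ring, by any set of maps representing a basis of $H_*(Q)$ \cite{CF}. By a theorem of Milnor, every class in the bordism ring contains a nonsingular algebraic set \cite[\S14.1]{BCR}. So $f$ is bordant to a regular map $g\colon N\to Q$, with $N$ compact and nonsingular. Doubling a bordism gives a closed manifold $W$, a function $t$ with regular zero set $M\sqcup N$, and a smooth map $\Phi\colon W\to Q$ extending $f$ and $g$. By the theorem quoted above, we may take $W$ to be a nonsingular algebraic set containing $N$. Apply Lemma~\ref{cut} with $Z=\emptyset$. The projection $M'\to Q$ is an admissible embedding, and its image is a model by Lemma~\ref{inverse}.

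(b) Apply (a) to the graph of $f$ in the good model $M\times Q$. A nearby model is the graph of a map $f_1$ close to $f$, and $f_1$ is admissible by Lemma~\ref{inverse}. This settles the case $Z=\emptyset$.

In general, use a homotopy from $f$ to $f_1$ to define a smooth family of maps $f_s$, $s\in S^1$, that takes the values $f$ and $f_1$ at two points. Apply Lemma~\ref{cut} to $W=M\times S^1$ and $\Phi(m,s)=(m,f_s(m))\in M\times Q$, with $t$ vanishing over these two points. The projection of $M'$ to $M\times Q$ is a model. It is close to the graph of $f$ and contains the graph of $f|_Z$. So it is the graph of the required map.
\end{proof}

For nonsingular algebraic sets, (a) goes back to Akbulut and King (see \cite[\S1]{A}), and a relative of (b) appears in \cite{GT}.

\subsection{Bundles, hypersurfaces and blow-ups}

A subbundle of $M\times\R^m$ is \emph{admissible} if its orthogonal projection is admissible. Its sections are regarded as maps to $\R^m$. Points of $\RP^{m-1}$ are regarded as projections of rank one.

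\begin{lem}\label{bundles}
Let $Q$ be a good model.
\begin{itemize}
\item[(a)] The connected components of $Q$ are good models.
\item[(b)] If $g\colon M\to Q$ is an admissible map of models, then the Poincar\'e duals of the classes in $g^*H^*(Q)$ are algebraic.
\item[(c)] Every vector bundle over $Q$ is isomorphic to an admissible one. If $\nu$ is admissible, then $\PP(\nu)$ is a good model.
\end{itemize}
\end{lem}

\begin{proof}
(a) By Proposition~\ref{approx}(a) each component is a model. By (E4) it is an admissible retract of $Q$, so it is good.

(b) Represent a homology class of $Q$ by a submanifold of some $Q\times S^m$ that is transverse to $g\times\id$. By Proposition~\ref{approx}(a) we may assume that this submanifold is a model. Its preimage in $M\times S^m$ is a model, whose projection to $M$ represents the dual of the pulled back class. Apply (E5).

(c) Approximate a classifying map by an admissible one. If $\nu\subset Q\times\R^m$ has projection $\Pi_\nu$, then $\PP(\nu)$ is the model cut out of $Q\times\RP^{m-1}$ by $(1-\Pi_\nu)\ell=0$. By the Leray--Hirsch theorem, all its cohomology is restricted from the good model $Q\times\RP^{m-1}$. Apply (b).
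\end{proof}

\begin{lem}\label{sheets}
\begin{itemize}
\item[(a)] A hypersurface $A$ in a good model $M$ that is itself a model is the transverse zero set of an admissible section $x_A$ of an admissible line bundle.
\item[(b)] Let $x$ be an admissible section of an admissible line bundle over a model, transverse to zero. If an admissible function $f$ vanishes wherever $x$ does, then $f/x$ is an admissible section of the dual bundle.
\item[(c)] Let $A_1,\dots,A_s$ be models that are hypersurfaces in general position in a good model $M$. Then their union is nice, and a function on it is admissible if it is admissible on each $A_i$.
\end{itemize}
\end{lem}

\begin{proof}
(a) There is a smooth such section of a smooth line bundle, and we may take the bundle to be admissible. Approximate the section by an admissible map that vanishes on $A$, and project to the line bundle.

(b) The components of $x$, together with equations of the model, are equations of $\{x=0\}$. By Lemma~\ref{hadamard}, $f=\langle a,x\rangle$ on the model, with $a$ admissible. Now $f/x$ is the projection of $a$ to the line bundle. Applying this to components, we can divide sections as well, and we can repeat the division.

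(c) The ideal of the union is generated by equations of $M$ and the components of $x_{A_1}\otimes\dots\otimes x_{A_s}$. For the second assertion we may assume, by induction and subtraction, that the function $f$ vanishes on $A_1,\dots,A_{s-1}$. By (b), on $A_s$ we have $f=\langle a,x_{A_1}\otimes\dots\otimes x_{A_{s-1}}\rangle$ with $a$ admissible. The right hand side is admissible and equals $f$ on the whole union.
\end{proof}

Let $C\subset M$ be models, with $C$ of positive codimension, and let $c\colon\R^N\to\R^r$ be equations of $C$. We realize the blow-up $\Bl_CM$ as the closure in $M\times\RP^{r-1}$ of the graph of $[c]\colon M-C\to\RP^{r-1}$.

\begin{lem}\label{blowup}
If $M$ and $C$ are good, then $\Bl_CM$ and its exceptional divisor $E$ are good models. If $S\subset M$ is a model that meets $C$ cleanly in a model of smaller dimension, then the natural embedding $\Bl_{S\cap C}S\to\Bl_CM$ is admissible.
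\end{lem}

\begin{proof}
Let $h$ be equations of $M$. By Lemma~\ref{hadamard} there are admissible matrices with $c=a\,c$ and $h=a'c$, such that $a=dc\,(dc)^+$ and $a'=dh\,(dc)^+$ on $C$. For $(m,\ell)\in M\times\RP^{r-1}$ consider the equations
\[
(1-\ell)c(m)=0,\qquad (1-a(m))\ell=0,\qquad a'(m)\ell=0 .
\]
For $m\notin C$ they say that $\ell=[c(m)]$. For $m\in C$ they say that $\ell\subset dc(T_mM)$. So their zero set is $\Bl_CM$.

Off $E$ the first equation alone cuts out the tangent space. At a point of $E$, its linearization confines $\dot m$ to a space of dimension $\dim C+1$. For $\dot m=0$ the other two confine $\dot\ell$ to the tangent space of $\PP(dc(T_mM))$. So the common kernel has dimension at most $\dim M$, and $\Bl_CM$ is a model.

The divisor $E$ is the projectivization of the admissible bundle $dc(TM|_C)$, so it is good. The blow-down map $b$ is admissible and has degree one. The kernel of $b_*$ lies in the image of $H_*(E)$, because $H_*(\Bl_CM,E)\cong H_*(M,C)$. Hence $H_*(\Bl_CM)$ is spanned by that image and the duals of $b^*H^*(M)$. These classes are algebraic by Lemma~\ref{bundles}(b).

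Finally, let $c'$ be equations of $S\cap C$, and write $c=a''c'$ by Lemma~\ref{hadamard}. The natural embedding is $(m,\ell)\mapsto(m,a''(m)\ell)$, which is admissible by (E2).
\end{proof}

\subsection{Proof of Theorem~\ref{monomial}}

We lift $p$ to a space in which being monomial is an open condition. Let $x_A$ and $y_B$ be sections defining the sheets, as in Lemma~\ref{sheets}(a). We construct successively good models $Q$ with admissible maps to $M\times N$, smooth lifts $\sigma\colon M\to Q$ of $(\id,p)$, and integers $0\le c_{AB}\le e_{AB}$. Each $Q$ will carry a good family of hypersurfaces, among which are members $D_A$ and $D_B$ for $A\in\cA$ and $B\in\cB$. We require the following.
\begin{itemize}
\item Near $\sigma(M)$, the pullback of $x_A$ is a local equation of $D_A$. The pullback of $y_B$ is $\prod_Ax_A^{c_{AB}}$ times a local equation of $D_B$.
\item The map $\sigma$ is admissible on each sheet in $Z$.
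\end{itemize}
Start with $Q=M\times N$, $D_A=A\times N$, $D_B=M\times B$ and $c_{AB}=0$.

Suppose that $c_{AB}<e_{AB}$ for some pair $A,B$. Blow up $D_A\cap D_B$. The strict transforms of the given hypersurfaces, together with the exceptional divisor, are in general position. Each nonempty intersection of them is the blow-up of an old intersection $S$ along $S\cap D_A\cap D_B$, or the exceptional divisor of such a blow-up. By Lemmas~\ref{blowup} and~\ref{inverse} the new family is good.

Let $y$ be the local equation of $D_B$. Then $y\circ\sigma$ is divisible by $x_A$. So $\sigma$ lifts to the chart in which $y/x_A$ is regular, and the lift misses the strict transform of $D_A$. Replace $D_A$ by the exceptional divisor and the other hypersurfaces by their strict transforms, and increase $c_{AB}$ by one. Then the first requirement holds again.

For the second, let $c$ be equations of the centre. Then $c\circ\sigma=x_A\gamma$ with $\gamma$ nowhere zero, and the lift is $(\sigma,[\gamma])$. A sheet in $Z$ is horizontal, so it differs from $A$, and $x_A$ is transverse to zero on it. By Lemma~\ref{sheets}(b), $\gamma$ is admissible on that sheet.

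After finitely many steps $c_{AB}=e_{AB}$ for all pairs. Then $\sigma$ misses every $D_B$. By Lemma~\ref{sheets}(c) and Proposition~\ref{approx}(b), we can approximate $\sigma$ by an admissible map $\sigma'$ that agrees with it on $Z$. The composite $\mu$ of $\sigma'$ with the projection to $M$ is an admissible diffeomorphism, close to the identity and equal to it on $Z$. By Lemma~\ref{inverse}, $\sigma'\circ\mu^{-1}$ is an admissible section of $Q\to M$. It is close to $\sigma$, so it also misses every $D_B$. By the first requirement, its projection to $N$ is monomial with exponents $e_{AB}$. \qed

\subsection{Proof of Theorem~\ref{good}}

Say that a closed manifold \emph{has good models} if it is $C^k$ diffeomorphic to a good model of class $k$ for every $k\ge2$. The main point is that this property survives blowing down.

\begin{lem}\label{descent}
Let $C\subset M$ be a closed submanifold of positive codimension. If $C$ and $\tilde M=\Bl_CM$ have good models, then so does $M$.
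\end{lem}

\begin{proof}
Fix $k\ge2$, and identify $C$ and $\tilde M$ with good models of much higher class. Take the normal bundle $\nu$ of $C$ to be admissible. Then $P=\PP(\nu\oplus\R)\subset\R^N$ is a good model containing $C$, and $\tilde P=\Bl_CP$ is good. Let $b\colon\tilde P\to P$ be the blow-down map.

The map $[v:t]\mapsto tv/(|v|^2+t^2)$ from $P$ to $\nu$, followed by a tubular neighbourhood map, identifies neighbourhoods of $C$ in $P$ and $M$. It lifts to a smooth map $\tilde P\to\tilde M$ that identifies neighbourhoods of the exceptional divisors, both of which we call $E$. Approximate this lift by an admissible map $g$. After changing the identification of $\tilde M$ with its model by an isotopy, we may assume that $g$ agrees with the lift near $E$. In particular $E\subset\tilde M$ is a model, by Lemma~\ref{inverse}. Let $\eta$ and $\theta$ be the sums of the squares of equations of $E$, on $\tilde P$ and $\tilde M$ respectively. Near $E$ both are positive smooth multiples of $|v|^2$.

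\smallskip
\emph{The embedding.} The map $(g,\eta^k,\eta^k\id)$ is an admissible embedding of $\tilde P$. By Lemma~\ref{inverse} there is an admissible $\Phi$ with $b=\Phi(g,\eta^k,\eta^k\id)$. Define an admissible map on $\tilde M$ by
\[
F=\big(\Phi(\,\cdot\,,0,0),\ \theta^k,\ \theta^k\id\big).
\]
Off $E$ it is an injective immersion. Near $E$ it equals $(b,0,0)+|v|^{2k}\psi$, where $\psi$ is smooth on $\tilde M$. Regarded as a function on $M-C$, the map $\psi$ has derivatives of order $s$ that are $O(|v|^{-s})$. So $F$ descends to a $C^k$ embedding of $M$, whose image $M'$ is tangent to $P\times0\times0$ along $C$.

\smallskip
\emph{The equations.} In the space containing $M'$, let $c$ be equations of $C$ and let $z$ be equations of $P$. Put $q=|c|^2$, and define $\beta(y)=(y,[c(y)])$ for $y\notin C$. By Lemma~\ref{sheets} we have $c\circ F=x_E\gamma$, with $\gamma$ admissible and nowhere zero. So $\beta\circ F$ extends to an admissible map $\tilde F=(F,[\gamma])$ on $\tilde M$. Along $E$ it agrees to first order with the standard embedding of $\tilde P$, so it is an embedding. Let $H$ be equations of its image.

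The function $z\circ F$ vanishes to order $2k$ along $E$. So $(z/q^k)\circ F$ is admissible on $\tilde M$, by Lemma~\ref{sheets}(b) and (E2). By Lemma~\ref{inverse} it equals $\Psi\circ\tilde F$ for an admissible $\Psi$. Near $C$ the derivatives of $\beta$ of order $s$ are $O(q^{-s/2})$. By (E1), the maps
\[
q^k\cdot(H\circ\beta)\qquad\text{and}\qquad z-q^k\cdot(\Psi\circ\beta)
\]
extend across $C$ with components in $\cC^k$. Their common zero set is $M'$. The differential of the first has kernel $TM'$ along $M'-C$, and that of the second has kernel $TP=TM'$ along $C$. So $M'$ is a model.

Finally, $F\colon\tilde M\to M'$ is admissible and has degree one, so it is onto in homology. By (E5), $M'$ is good.
\end{proof}

We first prove Theorem~\ref{good} for $\cA=\emptyset$, by induction on $\dim M$. We may assume that $M$ is connected and of positive dimension. If $C\subset M$ is a closed submanifold of positive codimension, then $C$ has good models by induction. So if $\Bl_CM$ has good models, then so does $M$, by Lemma~\ref{descent}.

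Conversely, suppose that $M$ has good models. By Proposition~\ref{approx}(b) the inclusion of a good model of $C$ is isotopic to an admissible embedding. By Lemmas~\ref{inverse} and~\ref{blowup}, $\Bl_CM$ has good models.

Mikhalkin \cite{Mi} proved that any two closed connected smooth manifolds of the same dimension are related by a finite sequence of blow-ups and blow-downs along closed smooth submanifolds. Since the sphere is good, $M$ has good models.

For general $\cA$ we use induction on the dimension and on the number of sheets. Choose $A\in\cA$. By induction we can identify $(M,\cA-\{A\})$, and also $A$ with its induced tico, with good models carrying good ticos. The inclusion $\iota\colon A\to M$ is monomial for these ticos. By Theorem~\ref{monomial} it is close to an admissible embedding $\iota'$ with the same exponents. Each intersection of $\iota'(A)$ with other sheets is the image of the corresponding intersection in $A$. So it is a good model, by Lemma~\ref{inverse}. By general position, a small isotopy of $M$ that preserves the other sheets carries $A$ to $\iota'(A)$. Composing the identification of $M$ with this isotopy completes the proof. \qed

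\subsection{Proof of Lemma~\ref{stable}}

Choose sections $x_A$ and $y_B$ of smooth line bundles that vanish transversally on the sheets. Let $P$ be the set of triples $(m,n,(u_B))$ satisfying
\[
y_B(n)=u_B\prod_Ax_A(m)^{e_{AB}}\qquad\text{for all }B,
\]
where each $u_B$ is a nonzero element of the appropriate line. Then $P\to M$ is a submersion of manifolds. To see this, use the independence of the $dy_B$ with $y_B(n)=0$, and solve the other equations for $u_B$. The sections of $P\to M$ are the monomial maps with the given exponents.

The sections belonging to $p$ and $p'$ are close. They agree on $Z$, because the monomials are nonzero on a dense subset of $Z$. Join them by a short path of sections that is constant on $Z$. This gives log submersions $p_t$ with $p_0=p$ and $p_1=p'$. In local trivializations
\[
\partial_t(y_B\circ p_t)=(\dot u_B/u_B)\;y_B\circ p_t .
\]
So $\dot p_t$ is a section of $p_t^*T^{\log}N$, and as such it vanishes on $Z$. Using the right inverse of $dp_t$ given by a metric, we find sections $\xi_t$ of $T^{\log}M$ that vanish on $Z$ and satisfy $dp_t(\xi_t)=-\dot p_t$. If $\phi_t$ is their flow, then $p_t\circ\phi_t$ does not depend on $t$. \qed

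\subsection{Proof of Lemma~\ref{constructible}}

Choose an algebraic set $Y\supset X$. We use induction on $\dim(Y-X)$, there being nothing to prove if $Y=X$. Let $Y_1$ be the Zariski closure of $Y-X$. Since $X$ is constructible, $X\cap Y_1$ lies in an algebraic set $Y_2\subset Y_1$ of smaller dimension. Note that $X-Y_2=Y-Y_1$.

Let $g$ and $q$ be polynomials with zero sets $Y_1$ and $Y_2$. On the compact set $X$, the polynomial $q$ vanishes wherever $g$ does. By the \L ojasiewicz inequality there are $s\geq1$ and $c>0$ such that $u=q^s/g$ satisfies $u^2<c$ on $Y-Y_1$. By the Positivstellensatz \cite[\S4.4]{BCR}, the strictly positive regular function $c-u^2$ on the affine real variety $Y-Y_1$ is a sum of squares of regular functions $r_1,\dots,r_m$. Put
\[
z=q\cdot(u,r_1,\dots,r_m)\ \text{ on }Y-Y_1,\qquad z=0\ \text{ on }Y_2 .
\]
Then $|z|^2=cq^2$, so $z$ is continuous on $X$.

The graph of $z$ over $Y-Y_1$ is Zariski closed in the region $\{q\neq0\}$. Indeed, its first coordinate satisfies $gz_0=q^{s+1}$, which forces $g\ne0$ in that region. Let $G_i=0$ be polynomial equations for this graph in $\{q\ne0\}$. The equations
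\[
qG_i=0,\qquad |z|^2=cq^2
\]
define an algebraic set $Y'$, which is the union of the graph and $Y_2\times0$. It contains the graph $X'$ of $z|_X$, a compact constructible set, and $Y'-X'\subset Y_2\times0$. Apply the induction hypothesis to $X'\subset Y'$. \qed

\subsection{Proof of Theorem~\ref{algebraization}}

\emph{Step 1: the attaching maps.} We show that, for every $k$, the $(V_i,\cA_i)$ can be identified with good models of class $k$, with good ticos, so that all $p_A$ are admissible. Order the sheets by increasing $i$, and within $V_i$ by decreasing level. Start with identifications of very high class from Theorem~\ref{good}. We alter them once for each sheet.

Let $A\in\cA_i$ have level $j$, and suppose that the maps of all earlier sheets are admissible. The induced tico of $A$ is good, by Lemma~\ref{bundles}(a). Let $Z$ be the intersection of $A$ with the union of the earlier sheets of $V_i$. Consider a sheet $S$ of $A$ in $Z$. It is a component of $A\cap A'$, where $A'$ is an earlier sheet, of level $j'\ge j$.

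By (T2), $\pi_i^{-1}(X_{j-1})$ is the union of the sheets of level less than $j$. So a dense subset of $S$ is mapped into $X_j-X_{j-1}$. By (T1) and (T3), $p_A$ maps this subset into $V_j-|\cA_j|$. Hence $S$ is horizontal for $p_A$.

Next we check that $p_A|_S$ is admissible. Recall that $\pi_j$ is injective over $X_j-X_{j-1}$. If $j'=j$, it follows that $p_A=p_{A'}$ on a dense subset of $S$, and hence on $S$. If $j'>j$, then $p_{A'}(S)$ lies in the union of the sheets of $V_{j'}$ of level at most $j$. Since $p_{A'}$ is monomial and $S$ is a sheet of $A'$, it lies in a single such sheet $B$. The level of $B$ is $j$, because $\pi_i(S)\not\subset X_{j-1}$. The same density argument gives $p_A=p_B\circ p_{A'}$ on $S$. In both cases $p_A|_S$ is admissible.

By Theorem~\ref{monomial} there is an admissible monomial map $p'$ close to $p_A$, with the same exponents and equal to $p_A$ on $Z$. By Lemma~\ref{stable}, $p_A=p'\circ\phi_1$, where $\phi_t$ is the flow of a vector field on $A$ that is tangent to its sheets and vanishes on $Z$.

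Extend this field to $V_i$ so that it is tangent to all sheets and vanishes on the earlier ones. To do so, make it independent of the coordinate defining $A$ in charts adapted to the tico, and patch with a partition of unity. Compose the identification of $V_i$ with the time-one map of the extension. Now $p_A$ is admissible, and nothing has changed on the earlier sheets. The number of alterations, and the loss of differentiability in each, depend only on the tower and on the class required.

\smallskip
\emph{Step 2: the embedding.} We construct topological embeddings $e_i\colon X_i\to\R^{N_i}$ with constructible images, such that $e_i\circ\pi_j$ is admissible for all $j\le i$. Suppose that $e_{i-1}$ is given. On a sheet $A\in\cA_i$ of level $j$, the map $e_{i-1}\circ\pi_i=e_{i-1}\circ\pi_j\circ p_A$ is admissible. By Lemma~\ref{sheets}(c), $e_{i-1}\circ\pi_i$ extends from $|\cA_i|$ to an admissible map $F$ on $V_i$. By the same lemma there is an admissible function $\theta_i$ on $V_i$ with zero set $|\cA_i|$. Define $e_i$ by
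\[
e_i=(e_{i-1},0,0)\ \text{ on }X_{i-1},\qquad e_i\circ\pi_i=(F,\theta_i,\theta_i\id)\ \text{ on }V_i .
\]
By (T1) this map is well defined and injective. It is continuous because $X_i$ is a quotient of the compact space $X_{i-1}\sqcup V_i$. Its image is the union of $e_{i-1}(X_{i-1})\times0\times0$ and the image of $V_i-|\cA_i|$ under an injective admissible map, so it is constructible.

\smallskip
\emph{Step 3: conclusion.} Inside the compact constructible set $e_n(X)$, the subset $e_n(X_i)$ is defined by the vanishing of the coordinates $\theta_{i+1},\dots,\theta_n$. Lemma~\ref{constructible} replaces $e_n(X)$ by a graph over it that is algebraic. In this graph the same coordinates define the images of the $X_i$. \qed

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}

The compact case of Theorem~\ref{main} is the combination of Theorems~\ref{existence} and~\ref{algebraization}. The locally compact case follows from it. Indeed, the one-point compactification of a real algebraic set is homeomorphic to a real algebraic set \cite[\S3.5]{BCR}, and so is the complement of a point in a real algebraic set.

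Corollary~\ref{cor}(a) follows from the same two theorems. For (b), pull a submersive tower back along the covering. Each $V_i$ is replaced by a finite covering of itself, and conditions (T1)--(T3) are preserved. \qed

\end{document}
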